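# Optimal spectral sketches of graphs in streams with deletions

Claude

*Autonomous unpublished manuscript*

## Abstract

A for-each spectral sketch of an $n$-vertex graph estimates any fixed Laplacian quadratic form to within a factor $1\pm\varepsilon$. The optimal size is $\tilde\Theta(n/\varepsilon)$ bits offline and in insertion-only streams. With deletions, the best known bound was $\tilde O(n/\varepsilon^2)$. We close this gap with a linear sketch of $\tilde O(n/\varepsilon)$ bits, and obtain the same optimal bound for all-pairs effective resistances. For arbitrary additive updates to edge weights, we prove that the optimal number of linear measurements is $\tilde\Theta(n^{6/5}\varepsilon^{-4/5})$. The upper bounds share a principle with the approach of Bulánek, Kumar, Meka, Nelson and Sarlós to turnstile streaming: add many hashed estimates whose errors are decorrelated.

## 1. Introduction

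Let $\mathcal P$ be the set of pairs from $[n]$, and let $w\in\mathbb R_{\ge0}^{\mathcal P}$ be the weights of a graph with Laplacian $L$. For a query $x\in\mathbb R^n$, put
$$q_{ab}=(x_a-x_b)^2,\qquad \mathcal E=x^\top Lx=\langle w,q\rangle .$$
An *$\varepsilon$-spectral sketch* is a randomized summary of $w$ from which, for each fixed $w$ and $x$, a decoder returns $(1\pm\varepsilon)\mathcal E$ with probability at least $2/3$. The query is revealed after the summary is built. Taking medians over $O(\log n)$ copies handles polynomially many fixed queries.

The sketch is *linear* if it is $Aw$ for a random matrix $A$ independent of $w$. A linear sketch can be maintained in one pass under insertions and deletions. Throughout, tildes hide powers of $\log n$, and $\lesssim$ hides an absolute constant.

### Previous results

Andoni et al. [ACK+] proved that $\Omega(n/\varepsilon)$ bits are necessary for $\varepsilon\gtrsim1/n$, even for cut queries. Jambulapati and Sidford [JS] achieved $\tilde O(n/\varepsilon)$ bits offline. Ding et al. [DGL+] achieved this bound in insertion-only streams. They also showed that $\tilde\Theta(n/\varepsilon)$ is the complexity of all-pairs effective resistances in that model.

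With deletions, the best bound for both problems was $\tilde O(n/\varepsilon^2)$, from the spectral sparsifier of Kapralov et al. [KLM+]. Liu, Nguyen, Shah and Woodruff [LNSW] recently obtained $\tilde O(n/\varepsilon)$ for *cut* queries, even with arbitrary weight updates. They note that their technique does not directly extend to spectral queries, and suggest that these may be substantially harder.

For arbitrary weight updates, the best spectral bound was $\tilde O(n^{6/5}\varepsilon^{-4})$ measurements, from the sparsifier of Chen, Khanna and Li [CKL]. Chen, Chen and Yang [CCY] proved that a constant-accuracy *sparsifier* requires $\Omega(n^{6/5})$ measurements.

### New results

**Theorem 1.** Simple unweighted graphs have a linear $\varepsilon$-spectral sketch with $O(n\varepsilon^{-1}\log^{5/2}n)$ counters of $O(\log n)$ bits each.

**Corollary 2.** Consider a stream of edge insertions and deletions on a simple graph. Edges may have positive integer weights at most $n^{O(1)}$, provided each is inserted and deleted with its full weight. One pass and $\tilde O(n/\varepsilon)$ bits suffice to $(1\pm\varepsilon)$-approximate, with high probability, any fixed $x^\top Lx$, any fixed $b^\top L^+b$, and all effective resistances simultaneously.

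Both results are optimal up to logarithmic factors, by [ACK+, DGL+].

**Theorem 3.** Consider graphs with arbitrary nonnegative real weights.

**(a)** There is a linear $\varepsilon$-spectral sketch with $O(n^{6/5}\varepsilon^{-4/5}\log^{12/5}n)$ measurements.

**(b)** There is a constant $\varepsilon_0>0$ such that, for large $n$ and $1/n\le\varepsilon\le\varepsilon_0$, every linear $\varepsilon$-spectral sketch needs $\Omega(n^{6/5}\varepsilon^{-4/5}/\log n)$ measurements. This holds even if all nonzero weights lie in $[1,2n]$.

In both upper bounds, each measurement involves only edges at one vertex. An update changes $O(\log^2n)$ counters, the random seed has $O(\log^3n)$ bits, and decoding takes polynomially many real operations. The coefficients are integers of magnitude at most $n^3$. Thus, for polynomially bounded integer weights, part (a) is a turnstile algorithm with $O(\log n)$ bits per counter. Part (b) concerns linear measurements; we do not claim it as a bit lower bound for arbitrary streaming algorithms.

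### The idea and its sources

Bulánek et al. [BKM+] answer linear queries by factoring the query matrix, hashing the intermediate vector into a CountSketch, and adding many coordinate estimates. Two facts give space proportional to $1/\varepsilon$ instead of $1/\varepsilon^2$:

1. A large error requires at least two independent collisions.
2. The errors of different estimates are nearly uncorrelated, so they add in $\ell_2$.

Their theorem does not apply directly here. Its error scales with $\|w\|_1$, and $\mathcal E$ can be far smaller. We keep the general principle of adding decorrelated estimates, and our sketch has analogues of both properties relative to $\mathcal E$.

We expand $w$ dyadically by repeated random halving, and hash each level into a $k\times k$ table by hashing the two endpoints of each edge. This product bucketing, with counters for each vertex and cell, is the one used for cuts in [LNSW]. In each cell the decoder replaces $q$ by the gradient of a carefully chosen potential. The squared error is governed by pairs of vertex-disjoint edges in the cell, and such a pair requires two collisions. The halving signs make the errors of all cells and levels exactly uncorrelated.

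The lower bound adapts the single-edge routing argument of [CCY], which we reprove in the form we need. We then show how to perturb about $\varepsilon^{-2}$ edges at once without changing the sketch.

## 2. The sketch

Pad with isolated vertices so that $n$ is a sufficiently large power of two. Let $k\le n$ be a power of two.

**Cells.** Make a left and a right copy of $[n]$. Regard the pair $ab$, with $a<b$, as joining the left copy of $a$ to the right copy of $b$. Both copies of $v$ have the value $x_v$. In Sections 2 and 3, vertices and incidence refer to this bipartite graph.

Identify each side with the field $\mathbb F_n$. Independently for each side, choose a uniform nonzero $\alpha$, and put $v$ in the bucket named by the first $\log_2k$ bits of $\alpha v$. Two distinct vertices on one side share a bucket with probability $(n/k-1)/(n-1)\le1/k$.

A *cell* consists of a left bucket, a right bucket, and the pairs between them. It has $m=2n/k$ vertices. Each pair lies in exactly one cell, and
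$$\Pr[e,e'\text{ lie in the same cell}]\le k^{-2}\quad\text{if }e,e'\text{ are vertex-disjoint}.\tag{1}$$

**Tables.** Let $\gamma\in\mathbb R^{\mathcal P}$ be independent of $w$. The *table of* $(\gamma_ew_e)_e$ stores
$$\sum_{e\in C,\ e\ni v}\gamma_ew_e$$
for every cell $C$ and vertex $v$ of $C$. It has $2nk$ counters, and an update changes two of them.

A *potential* is a real function $f$ on the vertices of a cell. Write $\nabla f(ab)=f(b)-f(a)$, where $a$ is the left endpoint. The table determines
$$\sum_{e\in C}\gamma_ew_e\nabla f(e)\tag{2}$$
for every $f$: multiply the counter of $v$ by $f(v)$, and subtract the left total from the right total.

**Halving.** Let $D=3\log_2n$. Choose independent sign vectors $s^0,\dots,s^{D-1}\in\{\pm1\}^{\mathcal P}$, each with pairwise independent uniform entries. Define
$$w^0=w,\qquad w^{j+1}_e=(1-s^j_e)w^j_e.$$
Then
$$w_e=\sum_{j<D}s_e^jw_e^j+w_e^D,\qquad \Pr[w^D\ne0]\le\frac1n,\qquad \mathbb E[w_e^jw_{e'}^j]=w_ew_{e'}\quad(e\ne e').\tag{3}$$
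For each $j<D$ we store the *main table*, which is the table of $(s_e^jw_e^j)_e$.

**A norm oracle.** Fix a level $j$ and a cell $C$. For a vertex set $U$ and a function $g$ on pairs, define the seminorm
$$\|g\|_{-U}=\Big(\sum_{e\in C,\ e\cap U=\varnothing}(w_e^jg_e)^2\Big)^{1/2}.$$
Write $\|g\|$ when $U=\varnothing$, and $\|g\|_{-u}$ when $U=\{u\}$.

**Lemma 4.** For every constant $c$, there are $O(\log n)$ further tables, depending only on the cells, $w^j$ and fresh randomness, with the following property. For any fixed $C$, $f$ and $|U|\le2$, they give a number $N(f,U)$ that, with probability at least $1-n^{-c}$, satisfies
$$\|\nabla f\|_{-U}\le N(f,U)\le2\|\nabla f\|_{-U}.$$

*Proof.* We modify the estimator of [AMS]. Take 4-wise independent uniform signs $\tau_e$ and, independently, 4-wise independent uniform bits $\beta_v$. By (2), one table gives
$$Z=\sum_{ab\in C}\tau_{ab}\beta_a\beta_bw^j_{ab}\nabla f(ab),\qquad Y=2^{|U|+2}Z^2\prod_{u\in U}(1-\beta_u).$$
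Edges meeting $U$ contribute nothing to $Y$. Hence $\mathbb EY=\|\nabla f\|_{-U}^2$ and $\mathbb EY^2\le3\cdot16^2\|\nabla f\|_{-U}^4$. A median of means of $O(\log n)$ copies estimates $\mathbb EY$ within a factor $1\pm\frac12$ with the required probability. Let $N$ be the square root of twice this estimate. ∎

We store two independent oracles at each level. The whole sketch has $O(\log^2n)$ tables, and therefore $O(nk\log^2n)$ counters.

**Decoding.** For a fixed level and cell, let $c_e=w_e^jq_e$ and
$$T=\sum_{e\in C}c_e,\qquad \Pi=\sum_{\substack{(e,e')\in C^2\\ e\cap e'=\varnothing}}c_ec_{e'}.$$
Put $\kappa=1$ for simple unweighted graphs and $\kappa=\sqrt m$ for arbitrary weights. We prove the following in Section 3.

**Proposition 5.** Using $x$ and polynomially many oracle calls, made in two nonadaptive rounds, one can choose a potential $f$ such that, if all answers are correct,
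$$\|q-\nabla f\|^2\lesssim\kappa\Pi+n^{-10}T^2.$$

Use one oracle for each round, and call the resulting potential $f_{j,C}$. The decoder evaluates the following estimate from the main tables, using (2):
$$\widehat{\mathcal E}=\sum_{j<D}\sum_C\sum_{e\in C}s_e^jw_e^j\nabla f_{j,C}(e).$$

**Proof of Theorems 1 and 3(a).** If $w^D=0$, then (3) gives $\mathcal E-\widehat{\mathcal E}=\sum_j\Delta_j$, where
$$\Delta_j=\sum_C\sum_{e\in C}s_e^jw_e^j\big(q_e-\nabla f_{j,C}(e)\big).$$
Let $\iota_j$ indicate that all oracle answers at level $j$ are correct. Taking $c$ large in Lemma 4, all $\iota_j$ equal $1$ with probability at least $1-1/n$.

Let $\mathcal F_j$ be generated by the cells, all oracle randomness, and $s^0,\dots,s^{j-1}$. Then $w^j$, $f_{j,C}$ and $\iota_j$ are $\mathcal F_j$-measurable, while $s^j$ is independent of $\mathcal F_j$. Thus the $\iota_j\Delta_j$ are martingale differences. Pairwise independence within each level gives
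$$\mathbb E\Big(\sum_j\iota_j\Delta_j\Big)^2=\sum_j\mathbb E\Big[\iota_j\sum_C\|q-\nabla f_{j,C}\|^2\Big].$$
At each level, (1) and (3) give $\mathbb E\sum_C\Pi\le\mathcal E^2/k^2$. Also $\sum_CT^2\le(2^D\mathcal E)^2=n^6\mathcal E^2$. By Proposition 5, the second moment above is
$$O(\kappa k^{-2}\log n)\,\mathcal E^2.$$
We make this at most $\varepsilon^2\mathcal E^2/10$ by taking

- $k=\Theta(\varepsilon^{-1}\log^{1/2}n)$ when $\kappa=1$;
- $k=\Theta(n^{1/5}\varepsilon^{-4/5}\log^{2/5}n)$ when $\kappa=\sqrt{2n/k}$.

By Chebyshev's inequality, the total failure probability is at most $1/10+2/n<1/3$. If the required $k$ exceeds $n$, store $w$ itself, which is within the claimed bound. ∎

## 3. Choosing the potential

This section proves Proposition 5. Fix a level $j$ and a cell, and assume all oracle answers are correct. An *edge* now means a pair in the cell with $w_e^j>0$. Let $T_u$ be the sum of $c_e$ over edges avoiding $u$, and let $T_{uv}$ be the sum over edges avoiding both $u$ and $v$.

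### 3.1 A cell with small $\Pi$ is close to a double star

**Lemma 6.** If $T>0$, there is an edge $uv$ with $T\,T_{uv}\le\Pi$ and $T_uT_v\le\frac32\Pi$.

*Proof.* Since $\Pi=\sum_{uv}c_{uv}T_{uv}$, some edge satisfies the first inequality. Let $X$ and $Y$ be the sums of $c_e$ over the other edges at $u$ and at $v$, respectively. The graph is bipartite, so each edge of the first kind is disjoint from each edge of the second. Hence $2XY\le\Pi$, and
$$T_uT_v=XY+T_{uv}(X+Y+T_{uv})\le\Pi/2+\Pi.\qquad∎$$

### 3.2 A potential for a double star

Fix $u$ and $v$ on opposite sides. Translate $x$ so that $x_u=0$, and put $y=x_v$. Let $I_e$ be the interval between the $x$-values of the endpoints of $e$, so that $|I_e|^2=q_e$.

For $0<\eta\le1/32$, let $\psi$ be the continuous function that equals $y$ when $|t-y|\le\eta|y|$, equals $t$ when $|t-y|\ge2\eta|y|$, and is linear on the two remaining intervals. Then $0\le\psi'\le2$. Wherever $\psi(t)\neq t$, we have $|t|\ge|y|/2$ and $|\psi(t)-t|\le\eta|y|$. Thus $|\psi(t)-t|\le2\eta|t|$ everywhere.

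Consequently $\varphi=\psi^2$ satisfies
$$\varphi(0)=0,\qquad\varphi(y)=y^2,\qquad|\varphi(t)-t^2|\le5\eta t^2,\qquad|\varphi'(t)|\le6|t|.\tag{4}$$

Call $M\subseteq\mathbb R$ a *$(\mu,\Lambda)$-mask* if it has the following two properties.

- **(M1)** Every edge $e$ at $u$ satisfies $\int_{I_e\cap M}6|t|\,dt\le\mu q_e$.
- **(M2)** Every edge $e$ avoiding $u$ and $v$ satisfies $w_e^jt^2\le\Lambda$ for almost all $t\in I_e\setminus M$.

Given a mask, define
$$f(z)=\pm\int_0^{x_z}\varphi'(t)\,\mathbf 1[t\notin M]\,dt,\tag{5}$$
with sign $+$ if $u$ is on the left and $-$ otherwise.

**Lemma 7.** Every edge $e$ at $u$ satisfies
$$|\nabla f(e)-q_e|\le\big(\mu+5\eta\,\mathbf 1[v\notin e]\big)q_e.\tag{6}$$
Moreover,
$$\|\nabla f\|_{-u}\le6\sqrt{\Lambda T_{uv}}+8T_u/\eta.\tag{7}$$

*Proof.* For $e=uz$, (4) and (M1) give $|\nabla f(e)-\varphi(x_z)|\le\mu q_e$. Now (6) follows from (4).

If $e$ avoids $u$ and $v$, then (M2) gives
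$$w_e^j|\nabla f(e)|\le6w_e^j|I_e|\sqrt{\Lambda/w_e^j}=6\sqrt{\Lambda c_e}.$$
These edges have total norm at most $6\sqrt{\Lambda T_{uv}}$.

Suppose $e$ contains $v$ but not $u$. If $|I_e|\le\eta|y|$, then $\varphi$ is constant on $I_e$, so $\nabla f(e)=0$. Otherwise $|t|\le(1+1/\eta)|I_e|$ on $I_e$, so $|\nabla f(e)|\le8q_e/\eta$. These edges have total norm at most $8T_u/\eta$. ∎

### 3.3 Constructing masks

**Unweighted graphs.** Every edge has $w^j_e=2^j$, so $\|\nabla x\|^2=2^jT$. Put $\tau=2^{-j}N(x,\varnothing)$ and $M=\{t:|t|>\tau\}$. Every edge has $|I_e|\le\tau$, so (M1) holds with $\mu=0$. Condition (M2) holds with $\Lambda=2^j\tau^2\le4T$. Therefore
$$\mu T+\sqrt{\Lambda T_{uv}}\le2\sqrt{T\,T_{uv}}.\tag{8}$$

**Arbitrary weights.** The $x$-values in the cell delimit fewer than $m$ bounded open gaps. On each gap, let $\omega(t)=N(g_t,\{u,v\})$, where $g_t(z)=\mathbf 1[x_z>t]$. This takes one call per gap. Set $\omega=0$ elsewhere. For $t$ in a gap,
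$$\max_e w_e^j\le\omega(t)\le2\sum_e w_e^j,$$
where $e$ ranges over edges avoiding $u,v$ with $t\in I_e$.

Let gap $i$ have length $\delta_i$ and value $\omega_i$. The squared lengths of the gaps inside $I_e$ sum to at most $q_e$. By Cauchy–Schwarz,
$$J:=\int\sqrt{\omega(t)}\,dt\le\Big(m\sum_i\delta_i^2\omega_i\Big)^{1/2}\le\sqrt{2mT_{uv}}.$$
For any $\mu>0$, put $\Lambda=(6J/\mu)^2$ and $M=\{t:\omega(t)t^2>\Lambda\}$. Condition (M2) is immediate.

If $J=0$, then $M$ is empty and (M1) holds. Otherwise, for $e$ at $u$ and $t\in I_e\cap M$,
$$|t|\le t^2\sqrt{\omega(t)/\Lambda}\le q_e\sqrt{\omega(t)/\Lambda}.$$
Integrating gives (M1). In either case,
$$\mu T+\sqrt{\Lambda T_{uv}}\lesssim\mu T+\sqrt m\,T_{uv}/\mu.\tag{9}$$

The calls used to construct the masks, for all $u$ and $v$, form the first round.

### 3.4 Selecting a candidate

The decoder does not know the best parameters and cannot measure $\|q-\nabla f\|$. It compares candidates with one another, in the spirit of Lepski's method in statistics.

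Let $\Gamma=\{2^{-i}:5\le i\le5\log_2n\}$. There is a candidate $\alpha$ for each ordered pair $(u,v)$ on opposite sides, each $\eta\in\Gamma$, and each $\mu\in\Gamma$. In the unweighted case use only $\mu=0$. The candidate has the potential $f_\alpha$ from (5), the set $U_\alpha=\{u\}$, and the *certificate*
$$b_\alpha=N(f_\alpha,\{u\})+2\mu N(f_\alpha,\varnothing)+10\eta N(f_\alpha,\{v\}).$$
Add a null candidate with $f_\alpha=0$, $U_\alpha=\varnothing$ and $b_\alpha=0$.

Let $q^\alpha$ equal $q$ on edges meeting $U_\alpha$ and zero elsewhere. By (6), $q_e/2\le\nabla f_\alpha(e)\le2q_e$ on those edges. Applying (6) again gives
$$\|\nabla f_\alpha-q^\alpha\|\le b_\alpha,\qquad\text{and hence}\qquad\|q-\nabla f_\alpha\|\le b_\alpha+\|q\|_{-U_\alpha}.\tag{10}$$
Define $\mathrm{OPT}=\min_\alpha\big(b_\alpha+\|q\|_{-U_\alpha}\big)$.

**Lemma 8.** $\mathrm{OPT}\lesssim\sqrt{\kappa\Pi}+n^{-5}T$.

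*Proof.* The null candidate gives $\mathrm{OPT}\le\|q\|\le T$, so assume $T>0$. Take $u,v$ from Lemma 6, named so that $T_u\le T_v$.

Consider a candidate with this pair and potential $f$. Since $|\nabla f|\le2q$ on edges at $u$,
$$\|\nabla f\|\le2T+\|\nabla f\|_{-u},\qquad\|\nabla f\|_{-v}\le2T_v+\|\nabla f\|_{-u}.$$
Together with (7) and $\|q\|_{-u}\le T_u$, this gives
$$\mathrm{OPT}\lesssim\big(\eta T_v+T_u/\eta\big)+\big(\mu T+\sqrt{\Lambda T_{uv}}\big).$$
For $0\le X\le Y$ with $Y>0$, choosing $\theta\in\Gamma$ nearest to $\sqrt{X/Y}$ shows that
$$\min_{\theta\in\Gamma}(\theta Y+X/\theta)\lesssim\sqrt{XY}+n^{-5}Y.\tag{11}$$
This also holds when $Y=0$. By Lemma 6, the first bracket can therefore be made $O(\sqrt\Pi+n^{-5}T)$.

In the unweighted case, (8) bounds the second bracket by $2\sqrt\Pi$. In the weighted case with $\sqrt m\,T_{uv}\le T$, (9) and (11) make it $O(\sqrt{\kappa\Pi}+n^{-5}T)$. In the remaining case $T^2<\sqrt m\,T\,T_{uv}\le\kappa\Pi$, and the null candidate suffices. ∎

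The decoder chooses the candidate minimizing
$$\operatorname{score}(\alpha)=b_\alpha+\max_\beta\Big(\tfrac12N(f_\beta,U_\alpha)-b_\beta\Big).$$
The calls for certificates and scores form the second round.

The maximum is nonnegative because of the null candidate. By (10), each of its terms is at most $\|q^\beta\|_{-U_\alpha}\le\|q\|_{-U_\alpha}$. Hence the minimum score is at most $\mathrm{OPT}$.

Let $\alpha$ be the chosen candidate, and let $\beta$ attain $\mathrm{OPT}$. Then $b_\alpha\le\mathrm{OPT}$ and
$$\|\nabla f_\beta\|_{-U_\alpha}\le N(f_\beta,U_\alpha)\le2(\mathrm{OPT}+b_\beta)\le4\,\mathrm{OPT}.$$
Since $\|q-\nabla f_\beta\|\le\mathrm{OPT}$, we get $\|q\|_{-U_\alpha}\le5\,\mathrm{OPT}$. Now (10) gives $\|q-\nabla f_\alpha\|\le6\,\mathrm{OPT}$. With Lemma 8, this proves Proposition 5. ∎

## 4. Proof of Corollary 2

Splitting weights into binary digits writes $L=\sum_i2^iL_i$ for $O(\log n)$ simple unweighted graphs. Apply Theorem 1 to each, with amplified success probability. This handles $x^\top Lx$.

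For the pseudoinverse we use the reduction of [JS]. The algorithm of [KLM+] computes a $(1\pm\delta)$-spectral sparsifier of a simple unweighted graph, with high probability, in one pass with deletions and $\tilde O(n/\delta^2)$ bits. Run it on each $L_i$ with $\delta=\sqrt\varepsilon/4$, independently of our sketch. This gives $\tilde L$ with $(1-\delta)L\preceq\tilde L\preceq(1+\delta)L$.

Given $b$, let $x=\tilde L^+b$, $x_*=L^+b$ and $R=b^\top L^+b$. On the range of $L$, the eigenvalues of $L^{1/2}\tilde L^+L^{1/2}$ lie in $[(1+\delta)^{-1},(1-\delta)^{-1}]$. Hence $x^\top Lx\le2R$ and
$$0\le R-(2b^\top x-x^\top Lx)=(x-x_*)^\top L(x-x_*)\le\frac{\delta^2}{(1-\delta)^2}R\le\frac\varepsilon9R.$$
The vector $x$ is independent of our sketch, so we can estimate $x^\top Lx$ with relative error $\varepsilon/4$. This determines $R$ within $\varepsilon R$. Effective resistances are the $\binom n2$ queries $b=\mathbf 1_u-\mathbf 1_v$, and a union bound covers them all. ∎

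## 5. The lower bound

We prove Theorem 3(b). We return to the original vertex set $[n]$; other notation is local to this section.

Fix a matrix $A$ with $r$ rows and columns $(a_e)_{e\in\mathcal P}$. We give a distribution on $(w,x)$, independent of $A$, on which every decoder errs with constant probability when $r$ is small. A *short combination* is a linear combination whose coefficient vector has Euclidean norm at most $1$.

**Fact 9.** In a finite family of vectors of rank at most $r$, all but at most $2r$ members are short combinations of the others.

*Proof.* Let $P$ be the orthogonal projection onto the space of linear dependencies. Since $\operatorname{tr}(I-P)\le r$, all but at most $2r$ indices have $P_{ii}\ge1/2$. For such an index, the dependency $P\mathbf 1_i/P_{ii}$ has $i$th entry $1$. Its other entries have squared norm $1/P_{ii}-1\le1$. ∎

### 5.1 The distribution

Let $c>0$ be a small constant chosen later, and put
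$$\varepsilon_0=\sqrt c,\qquad K=c/\varepsilon^2\in[1,cn^2],\qquad\delta=10^{-4},\qquad J=\lceil4\log_2n\rceil.$$
Let $t$ be the largest integer such that $d:=Jt(1+1/\delta)\le n^{1/5}K^{2/5}$. For large $n$ and small $c$,
$$t\ge1,\qquad t=\Omega(n^{1/5}K^{2/5}/\log n),\qquad d\le n/8.$$
Put $\ell=\lfloor n/(4d)\rfloor-1$. Then $\ell\ge1$ and $\ell\ge n/(12d)$.

A uniformly random permutation assigns the vertices to the following roles. We call this assignment the *layout*.

- The *anchor* consists of $\lfloor n/(4(t+2))\rfloor$ disjoint cliques of size $t+2$.
- There are *blocks* $B_0,\dots,B_\ell$ of size $d$. Each is partitioned into $J$ *gadgets* $(R,S)$, with $|R|=t$ and $|S|=t/\delta$.
- The remaining vertices, at least $n/2$ of them, are *terminals*.

Set $x=0$ on the anchor and $x=i/\ell$ on $B_i$. Give each terminal an independent uniform value in $\{0,1\}$. Define scales $\sigma_e$ as follows.

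- A *flat* pair has equal $x$-values. Its scale is $n$.
- A *step* pair joins consecutive blocks. Its scale is $\sqrt\ell$.
- A *long* pair joins terminals with different values. Its scale is an independent Bernoulli variable $\zeta_e$ with mean $p=K/n^2$.
- All other scales are zero.

Finally, let $w_e=\sigma_e\xi_e$, where the $\xi_e$ are independent with density $2\sin^2(\pi\xi)$ on $[1,2]$. All nonzero weights lie in $[1,2n]$.

Put $\mathcal E_0=\langle\sigma,q\rangle$, so that $\mathcal E\le2\mathcal E_0$. Step pairs contribute $d^2/\sqrt\ell\le\sqrt{12d^5/n}\le4K$ to $\mathcal E_0$. The contribution of long pairs has second moment at most $K^2/4+K/2\le K^2$. Therefore
$$\mathbb E\,\mathcal E_0^2\le25K^2.\tag{12}$$

Assume from now on that $r\le\delta nt/16$.

### 5.2 Routing one pair

Call an ordered pair of terminals $(u,z)$ *routable* if $a_{uz}=A(\phi'+\phi'')$, where:

- $\phi'$ is supported on step pairs, and $\|\phi'\|_2^2\le\ell$;
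- $\phi''$ is supported on pairs inside the anchor, inside a block, in $\{u\}\times B_0$, or in $\{z\}\times B_\ell$, and $\|\phi''\|_2\le n$.

Routability depends only on $A$ and the layout. In particular, it is independent of the terminals' $x$-values.

**Lemma 10** (after [CCY]). The vertices $u,z$ occupying two given terminal roles form a routable pair with probability at least $0.95$.

*Proof.* **Splitting a column.** Let $(R,S)$ be a gadget, and let $v$ lie outside the anchor and $R\cup\{z\}$. Consider the columns indexed by the anchor cliques and by the clique on $R\cup\{v,z\}$. Call $(v,R)$ *fine* if $a_{vz}$ is a short combination of the other columns in this family.

The family has at least $nt/8$ columns. When $v=u$, conditional on the unordered collection of cliques, $uz$ is uniform among their edges. By Fact 9, $(u,R)$ is fine with probability at least $1-16r/(nt)\ge1-\delta$.

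For fine $(v,R)$, split the minimum-norm combination as
$$a_{vz}=P_R(v)+Q_R(v).$$
Here $Q_R(v)$ collects the columns in $\{z\}\times R$. The remainder $P_R(v)$ uses pairs inside the anchor, inside $R$, and in $\{v\}\times R$.

**Moving between gadgets.** Take distinct gadgets $g=(R,S)$ and $g'=(R',S')$. For $v\in S\cup\{u\}$, define
$$F(v)=Q_R(v)-Q_{R'}(v)=P_{R'}(v)-P_R(v)$$
if both $(v,R)$ and $(v,R')$ are fine. Otherwise set $F(v)=0$. The first expression shows that these vectors have rank at most $2t$.

Condition on the anchor, $z$, $R$, $R'$ and the set $S\cup\{u\}$. The vectors $F(v)$ are then fixed, and $u$ is uniform in that set. By Fact 9, with probability at least $1-4\delta$,
$$F(u)=\sum_{v\in S}\lambda_vF(v)\qquad\text{for some }\|\lambda\|_2\le1.\tag{13}$$
Write $g\to g'$ if (13) holds and both $(u,R)$ and $(u,R')$ are fine. This has probability at least $1-6\delta$.

Suppose $g\to g'$, with $g$ in $B_i$ and $g'$ in $B_{i+1}$. Expand the right side of (13) using the expressions $P_{R'}(v)-P_R(v)$. The only step pairs used lie in the disjoint sets $\{v\}\times R'$, so their coefficients have norm at most $1$. All other pairs used lie inside the anchor or a block. Their coefficients have norm at most $2\|\lambda\|_1\le2d$.

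**Finding a chain.** There are $G=J(\ell+1)$ gadgets. Call $g$ *poor* if $g\to g'$ fails for more than $G/8$ other gadgets $g'$. The expected number of poor gadgets is at most $48\delta G$. So with probability at least $1-384\delta$, at most $G/8$ are poor. In that case every non-poor gadget has at least $G/2$ non-poor successors.

The relation $\to$ does not depend on how gadgets are grouped into blocks. Given everything except this grouping, each block is a uniform $J$-subset of the gadgets. It misses a given set of at least $G/2$ gadgets with probability at most $2^{-J}\le n^{-4}$. By a union bound, except with probability $n^{-2}$, every block contains a non-poor successor of every non-poor gadget.

Thus, with probability at least $0.95$, there is a chain $g_0\to\dots\to g_\ell$ with $g_i=(R_i,S_i)$ in $B_i$. Along it,
$$a_{uz}=P_{R_0}(u)+\sum_{i<\ell}\big(Q_{R_i}(u)-Q_{R_{i+1}}(u)\big)+Q_{R_\ell}(u).$$
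Expand each difference as above. Different differences use disjoint step pairs, so the step coefficients have squared norm at most $\ell$. The other coefficients have norm at most $2+2d\ell\le n$. ∎

### 5.3 A perturbation invisible to the sketch

For $\phi$ supported on $\operatorname{supp}\sigma$, write $|\phi|_\sigma^2=\sum_{\sigma_e>0}\phi_e^2/\sigma_e^2$. Define
$$\nu=\max\{\langle\phi,q\rangle:\ A\phi=0,\ \operatorname{supp}\phi\subseteq\operatorname{supp}\sigma,\ |\phi|_\sigma\le1\}.$$

**Lemma 11.** $\mathbb E\nu^2\ge K/320$.

*Proof.* Let $\mathcal G$ be the set of terminal pairs that are routable in both orders. By Lemma 10, for large $n$,
$$\mathbb E|\mathcal G|\ge0.9\binom{\lceil n/2\rceil}2\ge n^2/10.$$
For each long pair $e\in\mathcal G$, order its endpoints so that $x_u=0$ and $x_z=1$. Routability gives a vector $\phi^e$, supported on flat and step pairs, with
$$A\phi^e=a_e,\qquad|\phi^e|_\sigma^2\le2.$$

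Let $\mathcal K$ be the space of vectors supported on $\mathcal G$ that lie in $\ker A$ and have coordinate sum zero. Then $\dim\mathcal K\ge|\mathcal G|-r-1$. Let $\rho$ be the orthogonal projection of $q$ onto $\mathcal K$.

Given the layout, the variables $1-2q_e$ for $e\in\mathcal G$ are orthonormal, since they are distinct products of two independent uniform signs. Constants are orthogonal to $\mathcal K$, and $r+1\le n^2/20$. Hence
$$\mathbb E\|\rho\|_2^2=\tfrac14\mathbb E\dim\mathcal K\ge n^2/80,\qquad\langle\rho,q\rangle=\|\rho\|_2^2.$$

Now set
$$\phi=p\rho+\sum_{e\in\mathcal G\text{ long}}(\zeta_e-p)\,\rho_e\,(\mathbf 1_e-\phi^e).$$
Then $A\phi=0$. On long pairs $\phi_e=\zeta_e\rho_e$, and every other pair in the support of $\phi$ is flat or a step. So $\operatorname{supp}\phi\subseteq\operatorname{supp}\sigma$.

Averaging over the independent $\zeta_e$ gives
$$\mathbb E_\zeta\langle\phi,q\rangle=p\|\rho\|_2^2,\qquad\mathbb E_\zeta|\phi|_\sigma^2\le(p+p^2+2p)\|\rho\|_2^2\le4p\|\rho\|_2^2.$$
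The three terms bound, respectively, the long coordinates, the mean of the other coordinates, and their variance.

Since $\langle\phi,q\rangle\le\nu|\phi|_\sigma$, Cauchy–Schwarz gives
$$\mathbb E\nu^2\ge\frac{(\mathbb E\langle\phi,q\rangle)^2}{\mathbb E|\phi|_\sigma^2}\ge\frac p4\,\mathbb E\|\rho\|_2^2\ge\frac K{320}.\qquad∎$$

### 5.4 Proof of Theorem 3(b)

Every pair has $\sigma_eq_e\le1$, so $\nu^2\le\sum_e\sigma_e^2q_e^2\le\mathcal E_0$. By (12), Lemma 11 and the Paley–Zygmund inequality, $\nu^2\ge K/640$ with probability at least $2\gamma$. Here $\gamma>0$ is an absolute constant that does not depend on $c$. By Markov's inequality, $\Pr[\mathcal E_0>5K/\gamma]\le\gamma$.

Thus, with probability at least $\gamma$,
$$\frac{\nu}{\mathcal E_0}\ge\frac{\gamma}{5\sqrt{640K}}=\frac{\gamma\varepsilon}{5\sqrt{640c}}\ge30\varepsilon,$$
provided $c$ is small enough.

Condition on a layout, $x$ and $\sigma$ with this property. Choose $\phi\in\ker A$, supported on $\operatorname{supp}\sigma$, with
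$$|\phi|_\sigma\le\frac1{2\pi},\qquad\langle\phi,q\rangle=\frac\nu{2\pi}>4\varepsilon\mathcal E_0.$$
Fix a deterministic decoder. Let $\mathcal S$ be the set of vectors $w\in\prod_e[\sigma_e,2\sigma_e]$ on which it is correct. The vectors $w$ and $w+\phi$ have the same sketch, and a correct answer has error at most $2\varepsilon\mathcal E_0$. So they cannot both lie in $\mathcal S$, and
$$\Pr[w\in\mathcal S]+\Pr[w+\phi\in\mathcal S]\le1.\tag{14}$$

Let $h(\xi)=\sqrt2\,|\sin\pi\xi|\,\mathbf 1_{[1,2]}(\xi)$. The joint density of the $\xi_e$ is $H^2$, where $H=\prod_eh(\xi_e)$. Since $\int(h')^2=\pi^2$ and $\int hh'=0$, the derivative of $H$ along any vector $\theta$ has $L^2$ norm $\pi\|\theta\|_2$. Therefore
$$\tfrac12\int|H^2-H(\cdot-\theta)^2|\le\|H-H(\cdot-\theta)\|_{L^2}\le\pi\|\theta\|_2.$$
Take $\theta_e=\phi_e/\sigma_e$ on $\operatorname{supp}\sigma$ and zero elsewhere. The laws of $w$ and $w+\phi$ are then within total variation distance $1/2$. By (14), $\Pr[w\in\mathcal S]\le3/4$.

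Hence every deterministic linear sketch with at most $\delta nt/16$ rows errs with probability at least $\gamma/4$ on our distribution.

Finally, suppose a randomized linear $\varepsilon$-spectral sketch has $r_0$ rows. The median of constantly many copies has error probability below $\gamma/4$ on every input. By averaging, some fixed choice of its randomness has error below $\gamma/4$ on our distribution. It follows that
$$r_0=\Omega(nt)=\Omega\big(n^{6/5}\varepsilon^{-4/5}/\log n\big).\qquad∎$$
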